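\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\poly}{poly}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\p}[1]{\medskip\noindent\emph{#1.}\ }

\title{Quasi-linear-time computations for arbitrary mapping classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that computes the Nielsen--Thurston canonical form of an arbitrary mapping class: its type, its canonical reduction system, and the exact stretch factor and invariant foliations of every pseudo-Anosov component. On a word of length $n$ the algorithm uses $O(n\log^3 n)$ bit operations, and for the standard generators the implied constant is polynomial in the complexity of the surface. This improves the quadratic-time algorithm of Margalit, Strenner, Taylor, and Yurtta\c{s}, and removes their assumption that the input is pseudo-Anosov.
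\end{abstract}

\maketitle

\section{Introduction}

The first request in Problem~20 of Thurston's 1982 list \cite{Thurston} is for a program that finds the canonical form of a general surface diffeomorphism. Margalit, Strenner, Taylor, and Yurtta\c{s} \cite{MSTY} gave a quadratic-time algorithm for mapping classes that are known in advance to be pseudo-Anosov. In this paper we treat all mapping classes, in quasi-linear time.

Let $S=S_{g,p}$ be the orientable surface of genus $g$ with $p$ punctures, and assume that $\xi=\xi(S)=3g-3+p$ is positive. Each $f\in\Mod(S)$ has a canonical reduction system $\sigma(f)$. It is empty exactly when $f$ is periodic or pseudo-Anosov, and the first return map of $f$ to each component of $S\setminus\sigma(f)$ is of one of these two types. Following \cite{MSTY}, a \emph{Nielsen--Thurston package} for a pseudo-Anosov map is a train track together with a rational matrix whose largest real eigenvalue is the stretch factor, with the weights of the unstable foliation as an eigenvector.

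By the \emph{canonical form} of $f$ we mean the following data:
\begin{enumerate}
\item the curves of $\sigma(f)$;
\item for each component $W$ of $S\setminus\sigma(f)$ other than a pair of pants, a system of coordinate curves in $W$, the component $f(W)$, and the type of the first return map;
\item for each pseudo-Anosov first return map, the minimal polynomial of its stretch factor $\lambda$, the coordinates in $\Z[\lambda]$ of both invariant foliations, and a Nielsen--Thurston package.
\end{enumerate}

\begin{main}
Let $\Gamma$ be a finite generating set for $\Mod(S)$. There is a deterministic algorithm that takes any word of length $n$ in $\Gamma$ and, in time $O(n\log^3 n)$, returns the canonical form of the mapping class it represents, as well as its order if it is periodic. If $\Gamma$ is a standard generating set of Dehn twists and half-twists, then the running time is $\poly(\xi)\,n\log^3 n$.
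\end{main}

An algorithm must read its input, so the bound is optimal up to the logarithmic factors. We do not know whether these can be removed. Our problem contains the word problem, for which $O(n\log^3 n)$ is the best bound we know \cite{BS}. We do not address the conjugacy problem, we do not compute twisting coefficients along $\sigma(f)$, and we make no attempt to optimize the polynomial in $\xi$.

\p{Computing model and running time} Time means the number of steps on a multitape Turing machine. Two $N$-bit integers can be multiplied in time $O(N\log N)$ \cite{HH}. The symbol $\poly(\xi)$ stands for a universal polynomial. We call a computation on $N$-bit data \emph{fast} if it takes time $\poly(\xi)N\log^2N$. Arithmetic, greatest common divisors, and linear algebra in dimension $\poly(\xi)$ are all fast.

\p{The idea of our algorithm} We square $f$ until it becomes very large, and apply the resulting power to a pants decomposition. The image is a very long multicurve that meets $\sigma(f)$ comparatively few times. We round it, by simultaneous Diophantine approximation, to a multicurve $z$ that does not meet $\sigma(f)$ at all. The short curves in the complement of $z$ then fill a subsurface, one of whose boundary curves belongs to $\sigma(f)$. We cut along that curve and repeat. On a pseudo-Anosov piece, the coordinates of the iterates of a curve soon obey a short linear recurrence, which determines the stretch factor and the foliations exactly.

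\p{Prior work} The train track algorithm of Bestvina--Handel \cite{BH} solves the classification problem, with no known polynomial time bound. For a fixed surface, Bell--Webb \cite{BW} find the type and $\sigma(f)$ in polynomial time; they also report independent work of Margalit--Strenner--Yurtta\c{s}. Calvez \cite{Calvez} decides the type of a braid in quadratic time when the number of strands is fixed. Baroni \cite{Baroni} decides the type in time polynomial in both $n$ and $\xi$, without finding reducing curves. To our knowledge, there was previously no subquadratic algorithm for recognizing pseudo-Anosov classes on a general surface, and no algorithm for $\sigma(f)$ known to be polynomial in both $n$ and $\xi$.

Two papers are essential to ours. From \cite{MSTY} we take the principle that $O(\xi^2)$ iterations of a pseudo-Anosov map suffice to reach linear behavior, and we use their bound on the slopes of non-crossing saddle connections. From Bell--Schleimer \cite{BS}, who build on Dynnikov \cite{Dynnikov}, we take a fast algorithm for intersection numbers. That algorithm is the source of the speed-up on pseudo-Anosov input. Most of our work goes into the reducible case.

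\subsection{The main technical result}

Suppose that $\xi\ge2$. We use the coordinates of \cite[Section~3]{BS}. Fix a pants decomposition $P=\alpha_1\cup\dots\cup\alpha_\xi$ in which the two pairs of pants adjacent to each $\alpha_j$ form a four-holed sphere $X_j$. Choose a curve $\beta_j\subset X_j$ meeting $\alpha_j$ twice, and set $\beta_j'=T_{\alpha_j}(\beta_j)$. The \emph{coordinate system} $\Delta$ is the set of all $\alpha_j$, $\beta_j$, and $\beta_j'$. It fills $S$, and any two of its curves meet at most four times.

A multicurve or measured foliation $x$ is determined by the vector $\Delta(x)=(i(x,b))_{b\in\Delta}$. A mapping class $f$ is recorded by the matrix $\Delta(f)=(i(f(a),b))_{a,b\in\Delta}$. We define sizes by
\[
|x|=\sum_{b\in\Delta}i(x,b),\qquad |f|=2\sum_{a,b\in\Delta}i(f(a),b).
\]

\begin{theorem}\label{thm:main}
There is a polynomial $e$ such that the following hold whenever $\xi\geq2$, $f\in\Mod(S)$, and $a\in\Delta$.
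\begin{enumerate}
\item If $f$ is pseudo-Anosov, then the vectors $\Delta(f^k(a))$ with $k>96\xi^2$ satisfy a monic integer linear recurrence of order at most $16\xi$.
\item If $f=\prod T_\gamma^{n_\gamma}$ is a multitwist, then $\Delta(f^{11}(a))-\Delta(f^{10}(a))$ is the coordinate vector of the multicurve $\sum|n_\gamma|\,i(a,\gamma)\,\gamma$.
\item Let $h$ be a power of $f$ with $|h|\ge|f|^{e(\xi)}$, and let $N=\log|h|$. From $\Delta(f)$ and $\Delta(h)$ one can compute, in time $\poly(\xi)N\log^3N$, a subset of $\sigma(f)$ that is nonempty whenever $\sigma(f)$ is nonempty.
\end{enumerate}
\end{theorem}

We may and do assume that $e(\xi)>84\xi$. All logarithms have base $2$.

\subsection{The algorithm}\label{sec:alg}

There is one subroutine.

\p{The reduction algorithm} The input is $\Delta(f)$. The output is a curve of $\sigma(f)$, or else the word ``periodic'' or ``pseudo-Anosov.''
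\begin{enumerate}[label=\emph{Step \arabic*.},leftmargin=4em]
\item Compute $h=f^k$ for $k=1,2,4,\dots$, until $|h|\ge|f|^{e(\xi)}$ or until $k$ exceeds both $(84\xi)!$ and $8\xi^2e(\xi)\log|f|$.
\item If $|h|\ge|f|^{e(\xi)}$, apply Theorem~\ref{thm:main}(3). Return a curve if one is found, and otherwise return ``pseudo-Anosov.''
\item If not, apply Theorem~\ref{thm:main}(2) to $f^{(84\xi)!}$ and each $a\in\Delta$. Return a component of one of the resulting multicurves, or ``periodic'' if all are empty.
\end{enumerate}

\p{The main algorithm} Start with $\mu=\emptyset$. Put coordinates on the components of $S\setminus\mu$, and run the reduction algorithm on their first return maps. If a curve is returned, add its $f$-orbit to $\mu$ and begin again from $S$. If not, then $\mu=\sigma(f)$, and we use Theorem~\ref{thm:main}(1) to compute the data of the pseudo-Anosov components.

\begin{corollary}\label{cor:main}
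Given $\Delta(f)$, the main algorithm computes the canonical form of $f$ in time $\poly(\xi)N\log^3N$, where $N=\log|f|$.
\end{corollary}

\subsection{New tools and an outline of the proof}

Section~\ref{sec:example} contains an example, and Section~\ref{sec:coords} collects the results that we quote. In Section~\ref{sec:tracing} we prove the tracing lemma and use it to cut a surface along a long multicurve. In Section~\ref{sec:rec} we prove the first two statements of Theorem~\ref{thm:main}. The heart of the paper is the rounding lemma of Section~\ref{sec:round}, which gives the third statement. Section~\ref{sec:proof} assembles the pieces.

\section{An example}\label{sec:example}

Both mechanisms can be seen on the once-punctured torus, where curves are primitive vectors up to sign and $i(x,y)=|\det(x,y)|$.

Let $f(x)=x+\det(\gamma,x)\gamma$ be a twist about $\gamma=(3,5)$. The power $f^{1024}$ takes $(1,0)$ to $x=\pm(15359,25600)$, and $i(x,\gamma)$ is still $5$. Normalize the largest entry of $x$ to be $1$, and look for a small multiple that is nearly integral. The fifth multiple is within $1/5120$ of $(3,5)$, so rounding recovers $\gamma$. On larger surfaces rounding only gives a multicurve disjoint from $\sigma(f)$, and we must examine its complement.

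Now let $f=\left(\begin{smallmatrix}3&5\\1&2\end{smallmatrix}\right)$, the matrix that arises in \cite[Section~2]{MSTY}. The iterates of $v_0=(1,0)$ are $(3,1),(14,5),(67,24),\dots$, and their recurrence has polynomial $t^2-5t+1$. Its largest root is $\lambda=(5+\sqrt{21})/2$. Dividing the polynomial by $t-\lambda$ leaves $t+\lambda-5$, and $v_1+(\lambda-5)v_0=(\lambda-2,1)$ is the unstable direction.

\section{Coordinates}\label{sec:coords}

The goal of this section is to state the background results and to prove a general position lemma. Curves are essential, nonperipheral, simple, and taken up to isotopy. Multicurves may have parallel components. Two curves \emph{cross} if their intersection number is positive, and are \emph{disjoint} otherwise. The letter $\kappa$ denotes a quantity of the form $2^{\poly(\xi)}$ that may increase from one appearance to the next.

We assume $\xi\ge2$ unless we say otherwise. If $\xi=1$ we take three slopes as the coordinate system. Intersection numbers are then given by determinants, and $\Delta(f)$ determines the image of $f$ in $\mathrm{PSL}_2(\Z)$. The canonical form is read off from this matrix by a fast computation.

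\p{Standard train tracks} Let $m_j=i(x,\alpha_j)$ and $t_j$ be the Dehn--Thurston coordinates of $x$. Every $x$ is carried by a \emph{standard} track \cite[Sections~2.6--2.7]{PH}. Such a track is built from a model in each pair of pants and a left or right connector around each $\alpha_j$. We use the connectors that contain $\alpha_j$, whose weights are $m_j$, $|t_j|$, and $m_j+|t_j|$, and we comb the track to be trivalent.

A standard track has at most $6\xi$ branches, and its complementary regions are trigons and once-punctured monogons. Its weights are linear in the $m_j$ and $|t_j|$. Explicit piecewise-linear formulas convert among $\Delta(x)$, the Dehn--Thurston coordinates, and the weights; see \cite[Expos\'e~6]{FLP} and \cite{BS}. The largest weight agrees with $|x|$ up to a factor $\kappa$. We write $\|\cdot\|$ for the maximum norm.

\p{Intersection numbers} We use four standard facts.
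\begin{enumerate}[label=(I\arabic*)]
\item If $\delta_1,\dots,\delta_r$ fill $S$, then $i(x,y)\le2\big(\sum i(x,\delta_j)\big)\big(\sum i(y,\delta_j)\big)$. Indeed, two simple geodesic arcs in a complementary region meet at most twice.
\item We have $\big|i(T_\zeta^k(x),b)-|k|\,i(x,\zeta)\,i(b,\zeta)\big|\le i(x,b)$ \cite[Proposition~3.4]{FM}.
\item On the cone of weights of a standard track, $i(\delta,\cdot)$ is continuous, homogeneous, piecewise linear, and subadditive; see \cite{FLP} and \cite[Appendix~A]{Mirzakhani}.
\item If $y$ and $y'$ have weights $w$ and $w'$ on the same standard track, then $|i(x,y)-i(x,y')|\le\kappa\,|x|\,\|w-w'\|$. This is the Lipschitz inequality of Luo--Stong \cite{LS}, rewritten in our coordinates.
\end{enumerate}
Clearly $|f^{-1}|=|f|\ge2$. Applying (I1) to $\Delta$ gives
\[
i(x,y)\le2|x||y|,\qquad |f(x)|\le|f||x|,\qquad |fh|\le|f||h|.
\]
Applying it to the entries of $\Delta(h)$ shows that, if $\delta_1,\dots,\delta_r$ fill, then
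\begin{equation}\label{eq:fill}
|h|\le4\Big(\sum|\delta_j|\Big)\Big(\sum|h^{-1}(\delta_j)|\Big).
\end{equation}

\p{Filled subsurfaces} For a set of curves $F$, let $F^\perp$ be the set of curves disjoint from all members of $F$. It consists of the boundary curves $\partial F$ of the subsurface filled by $F$, together with the curves in the complementary subsurface. The set $\partial F$ consists of the members of $F^\perp$ that are disjoint from all of $F^\perp$. It is nonempty if $F$ and $F^\perp$ are nonempty. Each $\gamma\in\partial F$ has $|\gamma|\le2\sum_{\delta\in F}|\delta|$.

The number of curves in $\partial F$ plus twice the complexity of the complement is at most $2\xi$, and it drops whenever $F^\perp$ shrinks. So a chain of sets of the form $F^\perp$ has at most $2\xi$ strict inclusions, and a filling set contains a filling subset of size at most $2\xi$.

We also use \emph{arc surgery}. If a nonperipheral curve in a subsurface $W$ essentially crosses a simple proper arc $\rho$, then it crosses a boundary curve of a regular neighborhood of $\rho\cup\partial W$ in $W$.

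\p{Canonical reduction systems} Call a curve \emph{periodic} if a nonzero power of $f$ fixes it. Then $\sigma(f)$ is the set of periodic curves that are disjoint from all periodic curves \cite{BLM}. In particular, if $\mu\subseteq\sigma(f)$ is invariant, then $\sigma(f)\setminus\mu$ is the union of the canonical reduction systems of the first return maps on $S\setminus\mu$.

By the Riemann--Hurwitz formula, a periodic mapping class of $W$ has order at most $42|\chi(W)|$. Also $|\chi(S)|\le2\xi$. So if a component of $S\setminus\sigma(f)$ has periodic first return map, then some $f^j$ with $1\le j\le84\xi$ preserves it and is trivial on it.

\p{Three algorithms} We use the following as black boxes.
\begin{enumerate}[label=(A\arabic*)]
\item The computation of $i(x,y)$ from $\Delta(x)$ and $\Delta(y)$ is fast \cite[Theorem~1.2]{BS}. The rows and columns of $\Delta(f)$ are the coordinates of the curves $f^{\pm1}(b)$. So it is also fast to apply a mapping class to a multicurve, and to compose two mapping classes.
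\item A $d$-dimensional lattice basis with $N$-bit entries can be LLL-reduced, in a slightly relaxed sense, in time at most $\poly(d)N\log^3N$ \cite{NSV}. Hence, by \cite[(1.39)]{LLL}, given $\theta\in\Q^d$ and $0<\epsilon<1$ with $N$ bits, in the same time we can find an integer $1\le q\le2^{O(d^2)}\epsilon^{-d}$ and $w'\in\Z^d$ with $\|q\theta-w'\|\le\epsilon$.
\item The roots of a degree $d$ integer polynomial with $N$-bit coefficients can be found to $\poly(d)N$ bits in time at most $\poly(d)N\log^3N$ \cite{Pan}. By \cite{KLL} and (A2), the minimal polynomial of a root $\lambda$ can be found in the same time. That precision also decides the signs of real elements of $\Z[\lambda]$ with $N$-bit coefficients.
\end{enumerate}

\begin{lemma}\label{lem:generic}
There is a fast algorithm that, given a nonempty multicurve $x$, finds $u\in\Mod(S)$ with $|u|\le\kappa$ and a standard track that carries $u(x)$ with all weights at least $|x|/\kappa$.
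\end{lemma}

\begin{proof}
Let $b_j=\max\{i(x,\beta_j),i(x,\beta_j')\}$. By (I2) we have $m_j\le b_j$. Since $\beta_j$ and $\beta_j'$ fill $X_j$, we have $m_l\le4b_j$ whenever $\alpha_l\subseteq\partial X_j$. Order the indices so that the first has $b_j\ge|x|/3\xi$, and so that each later $X_j$ has an earlier $\alpha_l$ in its boundary.

We treat the indices in order, with $x$ always denoting the current multicurve. At index $j$, let $\zeta\in\{\beta_j,\beta_j'\}$ realize $b_j$, and apply $T_\zeta^k$ with $k=\lceil10|x|/b_j\rceil$. This changes no $m_l$ other than $m_j$. By (I2), the new $m_j$ is at least $19$ times the old $|x|$, and $|x|$ grows by a factor $O(\xi)$. The total growth is therefore at most $\xi^{O(\xi)}$. By the choice of ordering, $|x|/b_j$ and $k$ are at most $\xi^{O(\xi)}$ at every stage.

At the end, any two $m_j$ differ by a factor of at least $19$, and all exceed the original $|x|$. So all weights in the pairs of pants are at least $|x|/\kappa$. One more twist about each $\alpha_j$, in the direction that increases $|t_j|$, gives $|t_j|\ge m_j$. The product $u$ of all these twists is computed by repeated squaring.
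\end{proof}

\section{The tracing lemma}\label{sec:tracing}

The goal of this section is to put coordinates on the complement of a long multicurve. Polynomial-time tracing is due to Agol--Hass--Thurston \cite{AHT}, and the graph we construct is a version of the street complex of Erickson--Nayyeri \cite{EN}. We accelerate Rauzy--Zorich induction \cite{Rauzy,Zorich} by the method of the half-GCD algorithm \cite{Schonhage}. Bell--Schleimer apply that method to curve shortening \cite[Theorem~1.3]{BS}. We need a different output, so we give a proof.

\subsection{Interval exchanges}

A \emph{discrete interval exchange} consists of $d$ letters with positive integer lengths $w_a$, arranged in two rows. Each row cuts $\{1,\dots,\sum w_a\}$ into intervals, and the exchange translates each top interval to the bottom interval with the same letter. The \emph{itinerary} of a cycle is the vector counting its visits to the top intervals.

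\begin{lemma}\label{lem:trace}
If all lengths are less than $2^N$, then the itineraries of the cycles, with their multiplicities, can be listed in time $\poly(d)N\log^2N$. There are at most $d$ distinct itineraries.
\end{lemma}

\begin{proof}
We describe the induction, bound its total cost, and then accelerate it.

\p{The induction} Label the letters by the standard basis vectors. Let $a$ and $b$ be the last letters of the two rows, with $w_a\ge w_b$. If $a=b$, its interval consists of fixed points; we record its label and length and delete it. Otherwise we pass to the first return map on the complement of the last $w_b$ points. This subtracts $w_b$ from $w_a$, moves $b$ to just after $a$ in the row that $b$ ends, and adds the label of $a$ to that of $b$. If $w_a=w_b$, the letter $a$ is then deleted. If $w_a>w_b$, we say that $a$ \emph{wins}. The recorded labels are the itineraries, and there are $d$ deletions in all.

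A \emph{run} is a maximal sequence of steps with the same winner $a$. It cyclically permutes the set $J$ of letters that follow $a$ in the other row. So it replaces $w_a$ by
\[
w_a'=w_a-\sum_{j\in J}n_jw_j,\qquad n_j\in\{q,q+1\},
\]
where $q$ is found by one division. It ends when $0<w_a'\le w_c$, where $c\in J$ is the new last letter. In particular $q+1\le w_a/w_a'$. We define its \emph{cost} to be
\[
1+\log\frac{w_a}{w_a'}+\log\frac{w_c}{w_c-w_a'}.
\]
Deletions, and runs that end in a tie, have infinite cost. There are at most $2d$ of these.

\p{The total cost} Suppose that a run is followed by a run with winner $c$, and that $c$ keeps more than half of its length. Since $c$ loses at least $w_a'$, its final length exceeds $w_a'$. Lengths never increase, so in a sequence of consecutive runs with no halving the winners are distinct. There are at most $dN$ halvings, and hence $O(d^2N)$ runs. The second terms of the costs sum to at most $dN$. Each finite third term is at most the second term for the next run. So the sum $C$ of all finite costs is $O(d^2N)$.

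\p{Stability} Let $E$ be the matrix of a sequence of runs of total cost at most $s$, so that $w'=Ew$. Let $E^+$ be the matrix of absolute values of its entries. Then
\begin{equation}\label{eq:stable}
E^+w\le2^sw'
\end{equation}
in each coordinate. For one run this holds because $w_a+\sum n_jw_j\le2w_a$, and the inequality is preserved under composition. Thus applying $E$ to approximate lengths, in floating point, loses only $s+O(\log d)$ bits of relative precision. The entries of $E$, and of the matrix that updates the labels, have $O(s\log d)$ bits.

Next consider one run of cost $c_0$. Changing the lengths by relative error $2^{-c_0-5}$ changes $w_a'$ and $w_c-w_a'$ by relative error less than $1/20$. So the run is unchanged, and its cost changes by less than $1/2$. Therefore, if $m\ge16$ and we know the lengths to relative error $2^{-2m}$, we can \emph{examine} the next run. By this we mean that we either certify that its cost exceeds $m$, or perform it and assign it an integer \emph{charge}. The charge lies between the cost and the cost plus $3$, and is at most $m+5$. The total charge is at most $4C$.

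\p{The recursion} For $m\ge16$ a power of $4$, we define a procedure $\mathrm{Advance}(m)$. It receives the two rows and the current lengths to relative error $2^{-6m}$. It performs runs of total charge $s\le3m$, and returns the new rows and the two matrices. It stops only when $s$ plus the next cost is at least $m$.

The procedure repeats the following pass while $s<m$. First, if $m>16$, it calls $\mathrm{Advance}(m/4)$. Then it examines the next run, and stops if the cost exceeds $m$. We have $s\le(m-1)+3m/4+(m+5)\le3m$. By \eqref{eq:stable}, the lengths remain known to relative error $2^{-2m}$, which suffices for both parts of the pass.

A pass that ends by performing a run has charge at least $m/4$ when $m>16$, and at least $1$ in any case. So each call makes $O(1)$ passes. Apart from its recursive calls, it takes time $\poly(d)(m\log m+\log N)$, where $\log N$ accounts for the floating-point exponents. Moreover, if $c_m$ is the total number of calls at level $m$, then $c_{m/4}\le c_m+16C/m$.

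We now replace $C$ by its upper bound $O(d^2N)$, and choose $m_0$ with $5C<m_0\le20C$. Then $\mathrm{Advance}(m_0)$ stops only at a step of infinite cost. We perform that step in exact arithmetic and call $\mathrm{Advance}(m_0)$ again. Thus $c_{m_0}\le2d$ and $c_m=O(dC/m)$. Summing over the $O(\log C)$ levels gives the stated time.
\end{proof}

Draw a multicurve as parallel strands along the branches of a standard track. Number the strands in each directed branch from left to right. Passing to the next directed strand is a discrete interval exchange with $O(\xi)$ letters. So Lemma~\ref{lem:trace} gives a fast algorithm for the components of a multicurve.

\subsection{The gap graph}

Let $z$ be a multicurve carried by a standard track $\tau$ with all weights positive. A \emph{gap} is the strip between two adjacent strands in a branch. Each cusp of $\tau$ opens into a gap. Following the gaps from there, we arrive at another cusp; we call the resulting path a \emph{channel}.

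The \emph{gap graph} $G$ has a vertex for each complementary region of $\tau$, an edge for each channel, and a loop around the puncture in each punctured monogon. It is a trivalent ribbon graph with $O(\xi)$ edges. It is a spine for the components of $S\setminus z$ other than the annuli between parallel curves. For a channel $\eta$, let $v_\eta$ be the vector counting its passages along the branches of $\tau$.

\begin{lemma}\label{lem:gap}
There is a fast algorithm that computes $G$ and the $v_\eta$. Every curve disjoint from $z$ can be drawn in the thickening of $G$ without backtracking. If it then runs $n_\eta$ times along each channel $\eta$, it is carried by $\tau$ with weights $\sum n_\eta v_\eta+v'$. Here $v'$ is a nonnegative vector, given by an explicit linear function of the $n_\eta$, with $\|v'\|\le\kappa\sum n_\eta$.
\end{lemma}

\begin{proof}
Send each directed gap to the next one, except that a directed gap running into a cusp is sent to its own reverse. This is a discrete interval exchange with $O(\xi)$ letters, and we give each gap running into a cusp a letter of its own. A cycle that uses such a letter is a channel traversed in both directions. Its itinerary gives the two cusps and $2v_\eta$. So Lemma~\ref{lem:trace} proves the first statement.

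The second statement holds because $G$ is a spine. For the third, a path without backtracking crosses a trigon from one cusp to another, and so can follow a side. In a punctured monogon it follows the only side. The curve is thus transverse to the ties of $\tau$. It follows the side of a trigon between the channels $\eta$ and $\eta'$ exactly $(n_\eta+n_{\eta'}-n_{\eta''})/2$ times, where $\eta''$ is the third channel. It follows the side of a monogon $n_\eta/2$ times. These sides contribute $v'$.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $\mu$ be a multicurve with $N$-bit coordinates. There is a fast algorithm that finds, for each component $W$ of $S\setminus\mu$ with $\xi(W)\ge1$, a coordinate system $\Delta_W$ whose curves have $\Delta$-coordinates with $\poly(\xi)N$ bits. For curves in $W$, conversion between $\Delta_W$- and $\Delta$-coordinates is fast in both directions.
\end{lemma}

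\begin{proof}
By Lemma~\ref{lem:generic} we may assume that $\mu$ has positive weights on a standard track. Regard $W$ as a punctured surface. The corresponding component of the gap graph is dual to an ideal triangulation of $W$ with $O(\xi)$ edges. The classification of triangulated surfaces can be carried out in polynomial time, producing a canonical system of loops of polynomial length \cite{LPVV}. We use it to draw the coordinate system of a model surface in $W$, with $\poly(\xi)$ crossings with the triangulation. After we remove backtracking, Lemma~\ref{lem:gap} gives the $\Delta$-coordinates of these curves.

Conversion to $\Delta_W$-coordinates is an application of (A1) in $S$. In the other direction, by Lemma~\ref{lem:gap} it suffices to find the intersection number of a curve $\delta$ with each ideal edge $\rho$. If $\rho$ joins distinct punctures, then $i(\delta,\rho)=i(\delta,c)/2$, where $c$ bounds a neighborhood of $\rho$. If $\rho$ is a loop, then $i(\delta,\rho)=\max\{i(\delta,c_1),i(\delta,c_2)\}$, where $c_1$ and $c_2$ bound a neighborhood of $\rho$. Both formulas follow by listing the arcs of $\delta$ in that neighborhood. The curves $c$, $c_1$, and $c_2$ have polynomial length, so removing bigons one at a time gives their $\Delta_W$-coordinates. Now apply (A1) in $W$.
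\end{proof}

\section{Recurrences}\label{sec:rec}

In this section we prove the first two statements of Theorem~\ref{thm:main}, and we extract the pseudo-Anosov data from the first.

\subsection{Pseudo-Anosov maps}

Let $f$ be pseudo-Anosov with stretch factor $\lambda$. Fix an invariant singular Euclidean structure in which $f$ stretches horizontally. Let $\Sigma$ be the set of singularities and punctures, and let $K$ be the number of horizontal prongs at $\Sigma$. The Euler--Poincar\'e formula gives $K=-2\chi(S\setminus\Sigma)\le4\xi$.

Each curve has a geodesic representative in the metric completion that is a chain of saddle connections, and we fix one for each curve of $\Delta$. Slopes are taken in absolute value, so $f$ divides them by $\lambda^2$. We use the following result \cite[Proposition~3.1]{MSTY}: the slopes of pairwise non-crossing saddle connections have ratio at most $\lambda^{64\xi^2}$. This applies to the saddle connections of two disjoint curves.

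\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Each curve of $\Delta$ is disjoint from some $\alpha_j$. So any two slopes occurring in $\Delta$ have ratio at most $\lambda^{192\xi^2}$. Hence there is an $s$ such that all slopes in $\Delta$ exceed $s$, while all slopes in $f^k(a)$ are less than $s$ for $k>96\xi^2$. Fix $b\in\Delta$, and consider only such $k$.

The completed universal cover is CAT(0). A lift of $f^k(a)$ and a lift of $b$ share no saddle connection, so they meet in at most one point. They are linked at infinity exactly when they cross in the interiors of saddle connections, or when they meet over $\Sigma$ and their directions there alternate. Over a puncture the space of directions is a line, and alternation refers to the order on that line. Counting orbits of linked pairs gives
\[
i(f^k(a),b)=I_k+J_k,
\]
where $I_k$ counts crossings of the first kind and $J_k$ those of the second.

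Replace each point of $\Sigma$ by its circle of directions. Let $M$ be the double cover of the resulting compact surface that orients the horizontal foliation. Let $H$ and $V$ be the sets of directions in $\partial M$ of slope less than $s$ and greater than $s$. The map $f$ lifts to $M$, preserving the rightward direction and mapping $H$ into $H$.

Orient both lifts of each saddle connection of $f^k(a)$ to the right, and those of $b$ upward. We obtain classes $A_k\in H_1(M,H)$ and $B\in H_1(M,V)$ with $A_{k+1}=f_*A_k$. Since $H$ and $V$ are disjoint, the intersection pairing of these groups is defined. By the slope inequalities all crossings are positive, so $2I_k=\langle A_k,B\rangle$. Now $\chi(M)=-K$, and $H$ consists of $2K$ arcs, so $H_1(M,H)$ has rank $3K$. Thus $I_k$ satisfies the recurrence given by the characteristic polynomial of $f_*$, which has degree $3K$.

For $J_k$, consider the $K$ sectors at $\Sigma$ formed by the directions of slope less than $s$. The map $f$ induces a permutation of them. Each passage of $f^k(a)$ through $\Sigma$ enters by one sector and leaves by another. The signed number of sectors between the two does not depend on $k$; away from the punctures it is taken modulo the number of prongs. The directions of $b$ avoid the sectors, so the contribution of the passage to $J_k$ depends only on the entering sector. Hence $J_k$ satisfies the recurrence given by the characteristic polynomial of the permutation, which has degree $K$.

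The product of the two polynomials is independent of $b$ and has degree $4K\le16\xi$.
\end{proof}

\begin{proposition}\label{prop:pa}
Let $f$ be pseudo-Anosov and $N=\log|f|$. In time $\poly(\xi)N\log^3N$ we can compute from $\Delta(f)$ the minimal polynomial of $\lambda$, coordinates in $\Z[\lambda]$ for both foliations, and a Nielsen--Thurston package.
\end{proposition}

\begin{proof}
Fix $a\in\Delta$, and let $v_k=\Delta(f^{k_0+k}(a))$ with $k_0=96\xi^2+1$. We compute $v_0,\dots,v_{32\xi}$ by (A1). By Theorem~\ref{thm:main}(1), a relation that holds at $16\xi$ consecutive places holds from then on. So linear algebra gives the polynomial $r(t)\in\Z[t]$ of the shortest recurrence of the sequence.

The vectors $\lambda^{-k}v_k$ converge to a positive multiple of $\Delta(\F^u)$, where $\F^u$ is the unstable foliation \cite[Expos\'e~12]{FLP}. It follows that $\lambda$ is a simple root of $r$, and that all other roots have smaller modulus. By (A3) we find the minimal polynomial of $\lambda$; say it has degree $d$. Write $r(t)/(t-\lambda)=\sum c_jt^j$ with $c_j\in\Z[\lambda]$. This polynomial annihilates every term of the sequence other than the dominant one, and its value at $\lambda$ is positive. So $\sum c_jv_j$ is a positive multiple of $\Delta(\F^u)$. The stable foliation is obtained from $f^{-1}$.

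Using (A3) for signs, convert these coordinates to weights $w$ on a standard track. Write $w=A\theta$, where $\theta=(1,\lambda,\dots,\lambda^{d-1})^T$ and $A$ is rational. The action of $f$ is piecewise linear over $\Q$ and takes $w$ to $\lambda w$. So the $\Q$-span of the entries of $w$ is invariant under multiplication by $\lambda$, and hence equals $\Q(\lambda)$. Thus $A$ has rank $d$. Let $L$ be the companion matrix with $L\theta=\lambda\theta$, and set $D=AL(A^TA)^{-1}A^T$. Then $Dw=\lambda w$. The nonzero eigenvalues of $D$ are the conjugates of $\lambda$, which are roots of $r$. So the track and $D$ form a Nielsen--Thurston package.
\end{proof}

\subsection{Multitwists}

Since curves of $\Delta$ meet at most four times, the next lemma implies Theorem~\ref{thm:main}(2).

\begin{lemma}
Let $f=\prod T_\gamma^{n_\gamma}$ be a multitwist with all $n_\gamma\neq0$, and let $a$ and $b$ be curves. Then
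\[
i(f^k(a),b)-k\sum|n_\gamma|\,i(a,\gamma)\,i(b,\gamma)
\]
is independent of $k$ for $k\ge2i(a,b)+2$.
\end{lemma}

\begin{proof}
We may assume that $a$ and $b$ both cross the support of $f$. Put all curves in minimal position. Choose thin annuli about the curves $\gamma$ that miss $a\cap b$, and that $a$ and $b$ cross in straight arcs. Draw $a_k=f^k(a)$ by making the arcs of $a$ spiral linearly in the annuli. Then $a_k$ meets $b$ in $i(a,b)+k\sum|n_\gamma|\,i(a,\gamma)\,i(b,\gamma)$ points.

In the universal cover the annuli lift to \emph{strips}, which cut the plane into \emph{regions} arranged in a tree. Say that a lift of $a_k$ and a lift of $b$ are \emph{anchored} in a region if their arcs there either cross or join the same two strips. Up to deck transformations there are finitely many such pairs of arcs, and they do not depend on $k$.

We claim that if two such arcs $\rho\subset\tilde a_k$ and $\rho'\subset\tilde b$ end on the same strip, then their endpoints are less than $i(a,b)+1$ periods apart. Indeed, consider a translate of $\rho'$ along the strip that starts between the two endpoints. It enters a triangle or quadrilateral bounded by $\rho$, $\rho'$, and strips. It cannot cross $\rho'$, return to the first strip, or end on the second strip. So it crosses $\rho$, and at most $i(a,b)$ translates can do this. The claim follows.

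Crossing a strip changes the relative position of the endpoints by at least $k$ periods. By the claim, a pair of lifts is not anchored on both sides of a strip. Since the regions form a tree, the pair is anchored in at most one region.

A pair that is not anchored shares at most one strip and meets at most once. An anchored pair meets only in the anchoring region and in at most two adjacent strips. Whether it meets in such a strip depends only on the sign of $n_\gamma$ and the order of the endpoints on the anchored side. So the number of times it meets is independent of $k$.

Finally, $i(a_k,b)$ is the number of orbits of pairs of lifts that meet an odd number of times. The excess of $|a_k\cap b|$ over $i(a_k,b)$ thus comes only from anchored pairs, and is independent of $k$.
\end{proof}

\section{The rounding lemma}\label{sec:round}

The goal of this section is to prove Theorem~\ref{thm:main}(3). Fix $f$, let $\sigma=\sigma(f)$, and write $A\lesssim B$ to mean $A\le|f|^{\poly(\xi)}B$. In particular $\kappa\lesssim1$. All implied polynomials are universal and can be read off from the proofs.

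\subsection{Short periodic curves}

Exponential bounds for $\sigma$ on a fixed surface are due to Koberda--Mangahas \cite{KM} and Bell \cite{Bell}. We adapt Bell's polyhedral argument to obtain a bound that is uniform in $S$.

\begin{lemma}\label{lem:short}
There is an $R=|f|^{\poly(\xi)}$ such that the set
\[
\E=\{\delta : |f^j(\delta)|\le R\text{ for all }j\in\Z\}
\]
contains $\sigma$, and every periodic curve not in $\sigma$ crosses a member of $\E$.
\end{lemma}

\begin{proof}
Choose a standard track whose cone has full dimension and contains $\sigma$. Use the $m_j$ and $|t_j|$ as coordinates on this cone. For $b\in\Delta$, the functions $i(\cdot,b)$ and $i(\cdot,f^{-1}(b))$ are piecewise linear, and they take integer values at even integer points. By (I4), each of their linear pieces is half of an integer form with coefficients $\lesssim1$.

Cut the cone along the hyperplanes where two of these pieces agree. All of the functions are linear on each closed chamber, and the fixed points of $f$ in a chamber form a face. By Cramer's rule, the extreme rays of such a face contain multicurves of size $\lesssim1$. So $\sigma$ is a positive combination of at most $2\xi$ multicurves that are fixed by $f$ and have size $\lesssim1$.

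Let $F$ be the set of their components. These are periodic, so $\sigma\subseteq F^\perp$. By subadditivity, every curve in $F^\perp$ is disjoint from $\sigma$. Hence $\sigma\subseteq\partial F$, and $|\sigma|\lesssim1$. As $\sigma$ is invariant, this proves the first statement.

Any other periodic curve $\gamma$ is nonperipheral in a component $W$ of $S\setminus\sigma$ with periodic first return map. Some $b\in\Delta$ crosses $\gamma$. Either $b$ lies in $W$, or we may apply arc surgery to an arc of $b\cap W$. In both cases we obtain a curve $\delta\subset W$ that crosses $\gamma$ and has $|\delta|\le2|b|+2|\sigma|$. Its period is at most $84\xi$, so its whole orbit has size $\lesssim1$.
\end{proof}

Intersection with $P$ cannot detect twisting about $P$. The next lemma says that, for our purposes, nothing is lost.

\begin{lemma}\label{lem:pants}
Suppose that no $\alpha_j$ belongs to $\sigma$. For every power $h$ of $f$ and every curve $\delta$,
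\[
|h^{-1}(\delta)|\lesssim i(\delta,h(P))+|\delta|.
\]
\end{lemma}

\begin{proof}
Let $y=h^{-1}(\delta)$ and $m=i(y,P)=i(\delta,h(P))$. Let $t_j$ be the twist coordinates of $y$. Suppose that $t=\max|t_j|$ is attained at the pants curve $\alpha$. Since $|y|\le\kappa(t+m)$, it suffices to show that $t\lesssim m+|\delta|$.

Set $y_0=\sum|t_j|\alpha_j$. A standard track that carries $y$ also carries $y_0$, and the weights differ by at most $\kappa m$. By (I4), for every multicurve $x$,
\begin{equation}\label{eq:y0}
|i(x,y)-i(x,y_0)|\le\kappa m|x|.
\end{equation}

If $\alpha$ is periodic, it crosses some $\delta'\in\E$. Then
\[
t\le i(\delta',y_0)\le i(h(\delta'),\delta)+\kappa mR\le2R|\delta|+\kappa mR.
\]

If $\alpha$ is not periodic, it crosses $f^j(\alpha)$ for some $1\le j\le\xi$, since there are no $\xi+1$ distinct disjoint curves. As $h$ commutes with $f$, we have $i(y,f^j(y))=i(\delta,f^j(\delta))\lesssim|\delta|^2$. Using \eqref{eq:y0} twice gives
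\[
t^2\le i(y_0,f^j(y_0))\le i(y,f^j(y))+\kappa m\big(|f^j(y_0)|+|f^{-j}(y)|\big)\lesssim|\delta|^2+m(t+m).
\]
Again $t\lesssim m+|\delta|$.
\end{proof}

\subsection{Proof of the rounding lemma}

The use of simultaneous approximation to replace a large vector by a smaller one, while retaining its behavior under small linear forms, goes back to Frank--Tardos \cite{FT}.

\begin{proposition}[Rounding lemma]\label{prop:round}
There is a polynomial $e_0$ with the following property. Given a power $h$ of $f$ with $|h|\ge|f|^{e_0(\xi)}$, we can compute a subset of $\sigma$ in time $\poly(\xi)N\log^3N$, where $N=\log|h|$. The subset is nonempty provided that $\sigma$ is nonempty and contains no $\alpha_j$.
\end{proposition}

\begin{proof}
The construction uses a parameter $\epsilon=|f|^{-\poly(\xi)}$. We choose $\epsilon$ at the end of the proof, and $e_0$ after that. No implied constant below depends on either choice.

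\p{Rounding} Let $x=h(P)$. By Lemma~\ref{lem:generic}, some $u(x)$ with $|u|\le\kappa$ has weights $w$ on a standard track $\tau$, all at least $\|w\|/\kappa$. Apply (A2) to $w/\|w\|$. We obtain $1\le q\le\kappa\epsilon^{-6\xi}$ and an integer vector $w'$ within $\epsilon$ of $qw/\|w\|$. If $\|w\|\le2qR$, we return the empty set.

For small $\epsilon$ the entries of $w'$ are positive. They also satisfy the switch conditions, since the error at a switch is an integer of absolute value at most $3\epsilon$. So $w'$ is the weight vector of a multicurve $u(z)$. By (I4), every curve $\delta$ satisfies
\begin{equation}\label{eq:round}
\Big|\,i(\delta,z)-\frac{q}{\|w\|}\,i(\delta,x)\Big|\le\kappa\epsilon|\delta|.
\end{equation}
If $\delta\in\E$, then $i(\delta,x)=i(h^{-1}(\delta),P)\le R$. So $i(\delta,z)<\frac12+\kappa\epsilon R$, which is less than $1$ for small $\epsilon$. Thus every curve of $\E$ is disjoint from $z$.

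\p{The output} Compute the gap graph of $u(z)$ and carry it back by $u^{-1}$. By Lemma~\ref{lem:gap}, a curve of $\E$ only uses channels $\eta$ with $\|v_\eta\|\le\kappa R$. Let $G_0$ be the subgraph formed by all channels satisfying this bound and by the loops around punctures, with hanging trees removed. Its thickening $U$ is a $\pi_1$-injective subsurface that is disjoint from $z$ and contains every curve of $\E$.

By Lemma~\ref{lem:gap} we can compute the $O(\xi)$ nonperipheral boundary curves of $U$. We return those that are fixed by $f^j$ for some $1\le j\le\xi$. Apart from the one use of (A2), all of these computations are fast.

A returned curve is periodic. As a boundary curve of $U$, it crosses no member of $\E$. By Lemma~\ref{lem:short} it lies in $\sigma$.

\p{The output is nonempty} Assume that $\sigma$ is nonempty and contains no $\alpha_j$. Summing Lemma~\ref{lem:pants} over $\delta\in\Delta$ gives $|h|\lesssim|x|$. So $\|w\|>2qR$ when $e_0$ is large. Curves of $\sigma$ have period at most $\xi$, so it remains to show that one of them is a boundary curve of $U$.

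Suppose not. Each $\gamma\in\sigma$ lies in $U$, and is then nonperipheral there. It essentially crosses the arc dual to some edge of $G_0$. By arc surgery it crosses a curve $\delta_\gamma\subset U$ that runs over each edge at most twice. Lemma~\ref{lem:gap} gives $|\delta_\gamma|\lesssim1$. Since $\delta_\gamma$ is disjoint from $z$, the estimate \eqref{eq:round} gives $i(\delta_\gamma,x)\lesssim\epsilon\|w\|\lesssim\epsilon|h|$. By Lemma~\ref{lem:pants},
\[
|h^{-1}(\delta_\gamma)|\lesssim\epsilon|h|+1.
\]

Let $F_0=\E\cup\{\delta_\gamma:\gamma\in\sigma\}$ and $F_j=F_0\cup f(F_0)\cup\dots\cup f^j(F_0)$. We claim that $F_{2\xi}$ fills $S$. We have $F_{j+1}^\perp=F_0^\perp\cap f(F_j^\perp)$. So once two consecutive sets $F_j^\perp$ agree, all later ones do, and this happens for some $j\le2\xi$. The stable set $Z=F_{2\xi}^\perp$ satisfies $f^{-1}(Z)\subseteq Z$. Equality holds, for otherwise the sets $f^{-j}(Z)$ would form an infinite strictly decreasing chain.

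If $Z$ were nonempty, then $\partial F_{2\xi}$ would be a nonempty invariant multicurve. It would consist of periodic curves disjoint from $F_0$. But a periodic curve $\gamma$ in $\sigma$ crosses $\delta_\gamma$, and any other periodic curve crosses a member of $\E$. This proves the claim.

Because $h$ commutes with $f$, every $\delta\in F_{2\xi}$ satisfies $|\delta|\lesssim1$ and $|h^{-1}(\delta)|\lesssim\epsilon|h|+1$. Apply \eqref{eq:fill} to a filling subset of at most $2\xi$ such curves. We obtain
\[
|h|\le R'(\epsilon|h|+1)
\]
for some $R'=|f|^{\poly(\xi)}$ that is independent of $\epsilon$. Choose $\epsilon\le1/2R'$, small enough also for the rounding step. Then $|h|\le2R'$, which is false when $e_0$ is large.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first two statements were proved in Section~\ref{sec:rec}. For the third, we must remove the condition on $P$ in Proposition~\ref{prop:round}.

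Applying Lemma~\ref{lem:generic} to $\alpha_1$ gives a curve $c=u(\alpha_1)$ that crosses every $\alpha_j$. The twist $T=T_c=uT_{\alpha_1}u^{-1}$ has $|T|\le\kappa$. For $k\ne0$ we have $i(T^k(\alpha_j),\alpha_j)>0$, so $T^k(\alpha_j)$ is not a curve of $P$. Hence no two of $P,T(P),\dots,T^\xi(P)$ share a curve. Since $\sigma(f)$ has at most $\xi$ curves, some $T^k(P)$ contains none of them.

For $0\le k\le\xi$, apply Proposition~\ref{prop:round} to $T^{-k}fT^k$ and $T^{-k}hT^k$, and apply $T^k$ to the output. Conjugation changes sizes by a factor of at most $\kappa$, so the size hypothesis holds if $e$ is large enough. The union of the outputs is the required subset.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We first check the reduction algorithm. For $\xi=1$ it is replaced by a computation in $\mathrm{PSL}_2(\Z)$, so assume $\xi\ge2$. Step~1 performs $\poly(\xi)+O(\log N)$ squarings of matrices with $\poly(\xi)N$ bits. By (A1) it takes time $\poly(\xi)N\log^3N$.

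Suppose that we reach Step~2. Then $f$ is not periodic, since the powers of a periodic class have size at most $|f|^{84\xi}$. So if Theorem~\ref{thm:main}(3) finds no curve, $f$ is pseudo-Anosov.

Suppose that we reach Step~3. We claim that $f$ has no pseudo-Anosov component. Such a component would have return time $j\le2\xi$, and its stretch factor would satisfy $\lambda\ge2^{1/(4\xi)}$ by Penner's bound \cite{Penner}. For a curve $c$ in the component, $|f^{kjl}(c)|$ grows like $\lambda^{kl}$ as $l\to\infty$, and is at most $|f^k|^{jl}|c|$. Hence
\[
|f^k|\ge\lambda^{k/j}\ge2^{k/(8\xi^2)}>|f|^{e(\xi)}
\]
for the last $k$ in Step~1. This contradiction proves the claim.

It follows that $f^{(84\xi)!}$ is a multitwist whose support is $\sigma(f)$. It is a product of $\poly(\xi)$ of the powers found in Step~1, so it has $\poly(\xi)N$ bits. Every curve crosses some $a\in\Delta$. So Theorem~\ref{thm:main}(2) and Lemma~\ref{lem:trace} either produce a curve of $\sigma(f)$ or show that $f$ is periodic.

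We now check the main algorithm. By induction, $\mu$ is always an invariant subset of $\sigma(f)$. So there are at most $\xi+1$ rounds. By Lemma~\ref{lem:short}, $\mu$ has $\poly(\xi)N$ bits in every round. This is why each round starts again from $S$: the sizes do not compound.

Lemma~\ref{lem:cut} gives coordinate systems $\Delta_W$ with $\poly(\xi)N$ bits. For $a\in\Delta_W$, the curve $f^j(a)$ lies in $W'$ exactly when it crosses a curve of $\Delta_{W'}$. So (A1) determines $f(W)$, the return time $j\le2\xi$, and the matrix $(i(f^j(a),b))_{a,b\in\Delta_W}$ of the first return map. This matrix has $\poly(\xi)N$ bits. A curve returned by the reduction algorithm lies in $\sigma(f)$, and Lemma~\ref{lem:cut} converts it to $\Delta$-coordinates.

When no curve is returned, we have $\mu=\sigma(f)$ and we know the type of each component. Proposition~\ref{prop:pa} supplies the remaining data.
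\end{proof}

\begin{proof}[Proof of the Main Theorem]
Compute $\Delta(f)$ as in \cite[Section~3]{BS}, by splitting the word in half, recursing, and composing by (A1). This takes time $O(n\log^3n)$, and $\log|f|=O(n)$. For the standard generators both constants are $\poly(\xi)$. Now apply Corollary~\ref{cor:main}. If $f$ is periodic, its order is at most $84\xi$. We find it by applying the word problem algorithm of \cite[Theorem~1.1]{BS} to the first $84\xi$ powers of the word.
\end{proof}

\end{document}
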